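# The white-noise Anderson Hamiltonian on Dirichlet spaces of spectral dimension below four

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $L$ generate a symmetric Dirichlet form on a finite measure space, and let $\xi$ be white noise. We construct the renormalised operator $L-\xi+\infty$ under one hypothesis: the heat kernel is $O(t^{-d/2})$ for some $d<4$. No metric, locality, gradient bound or continuity of the heat kernel is assumed. The threshold $4$ cannot be raised. The result covers the Neumann problem on three-dimensional Lipschitz domains, bounded measurable coefficients, fractals and non-local operators. We also prove a Weyl law and continuity in $L$, which gives homogenisation without periodicity.

## 1. Introduction

### Previous results

The Anderson Hamiltonian $-\Delta-\xi$ needs renormalisation from dimension two on. It was constructed on $\mathbb T^2$ by Allez and Chouk [1], on $\mathbb T^3$ and on Dirichlet boxes in [14, 17], with Neumann conditions on squares in [7], and on closed surfaces in [19, 2]. The following are the strongest extensions known to us.

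* Matsuda and van Zuijlen [18] treat the Dirichlet Laplacian on bounded domains in the full subcritical regime. They leave open the Neumann operator with three-dimensional white noise. Gerencsér and Hairer [12] treat the corresponding parabolic equation on a cube.
* Ferdinand, Mackowiak and Minguella [11] treat the Euclidean fractional Laplacian and the harmonic oscillator in the full subcritical regime, with Weyl laws.
* Regularity structures cover smooth manifolds [8, 15] and sufficiently differentiable coefficients [4]. Homogenisation of the parabolic Anderson model is known in two dimensions for periodic coefficients that are at least Hölder continuous [6, 16].
* On rough metric measure spaces, Chen and Yang [5] solve additive-noise equations for which Wick renormalisation suffices, using regularity of the heat kernel.

These constructions use Euclidean structure or local regularity. We show that the Anderson Hamiltonian needs neither.

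### Results

Let $(X,\mu)$ be a standard Borel space with $0<\mu(X)<\infty$. We write $dx$ for $d\mu(x)$, and statements about kernels hold almost everywhere. Let $(\mathcal E,\mathcal F)$ be a symmetric Dirichlet form on $L^2(\mu)$ with generator $L\ge0$, and put $\mathcal E_1(f)=\mathcal E(f)+\|f\|_2^2$. Assume that for some $d<4$,

$$\|e^{-tL}\|_{1\to\infty}\le C_*t^{-d/2},\qquad 0<t\le1.\tag{U}$$

Increasing $d$ if necessary, we take $2<d<4$ and set $\kappa=1-d/4\in(0,\frac12)$.

Let $\xi$ be white noise on $L^2(\mu)$. A *regularisation* is a family $(\xi_\varepsilon)_{0<\varepsilon\le1}$ of measurable centred fields, jointly Gaussian with $\xi$, whose covariances $r_\varepsilon$ satisfy, for $f\in\mathcal F$:

* **(R1)** $r_\varepsilon\ge0$, $\ \mathbb E\xi_\varepsilon(x)^2\le C\varepsilon^{-d/2}$ and $\int r_\varepsilon(x,y)\,dy\le1$;
* **(R2)** $\iint r_\varepsilon(x,y)(f(x)-f(y))^2\,dx\,dy\le C\varepsilon\,\mathcal E_1(f)$;
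* **(R3)** $\mathbb E(\xi_\varepsilon(f)-\xi(f))^2\le C\varepsilon^{1/4}\mathcal E_1(f)$.

The *heat regularisation* $e^{-\varepsilon L}\xi$ always qualifies, by (U) and the spectral theorem.

**Theorem 1.** Assume (U). There is a random self-adjoint operator $H=H(\xi)$ on $L^2(\mu)$ with the following properties.

**(a)** For every regularisation there are deterministic bounded functions $c_\varepsilon$ such that $H_\varepsilon=L-\xi_\varepsilon+c_\varepsilon$ satisfies
$$\mathbb E\|(H_\varepsilon+\mathrm i)^{-1}-(H+\mathrm i)^{-1}\|^p\le C_p\,\varepsilon^{\delta p}\qquad(1\le p<\infty),$$
where $\delta=\delta(d)>0$. For $t>0$, the solution operators $e^{-tH_\varepsilon}$ of the parabolic Anderson model converge to $e^{-tH}$ in norm, in probability.

**(b)** $H$ has compact resolvent, and $\mathbb P(\inf\operatorname{spec}H<-t)\le C_pt^{-p}$ for all $t,p\ge1$.

**(c)** Almost surely, $\|(H+\lambda)^{-1}-(L+\lambda)^{-1}\|\le C\lambda^{-1-\kappa/2}$ for all large $\lambda$. In particular the ordered eigenvalues satisfy
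$$E_k(H)=E_k(L)\big(1+O(E_k(L)^{-\kappa/2})\big).$$

**(d)** For each $h\in L^\infty$, almost surely $H(\xi+h)=H(\xi)-h$.

**(e)** Suppose that Dirichlet generators $L_n$ on $L^2(\mu)$ satisfy (U) with the same constants and converge to $L$ in norm resolvent sense. Then the associated operators converge to $H$ in norm resolvent sense, in probability.

The constants depend only on $d$, $C_*$, $\mu(X)$, $p$ and the constant in (R1)–(R3).

Properties (c) and (d) show that the counterterm erases neither $L$ nor the noise. They also force the restriction on the dimension.

**Theorem 2.** Let $L$ generate any symmetric Dirichlet form on $L^2(\mu)$. Suppose that a random self-adjoint operator $H(\xi)$ is almost surely bounded below, satisfies (d), and obeys $\lambda\|(H+\lambda)^{-1}-(L+\lambda)^{-1}\|\to0$ almost surely as $\lambda\to\infty$. Then (U) holds with $d=4$.

Theorem 1 applies in particular to the following.

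1. The operator $-\operatorname{div}(a\nabla)$ in dimension two or three, with $a$ symmetric, uniformly elliptic, bounded and merely measurable. One may impose Dirichlet conditions on any bounded open set, or Neumann conditions on any bounded Lipschitz domain. This includes the case left open in [18]. Convolution with a nonnegative compactly supported mollifier at length $\sqrt\varepsilon$ is a regularisation: use an $H^1$ extension for (R2), and extension by zero in $H^{1/4}$ for (R3).
2. Any $G$-convergent sequence of such Dirichlet problems with fixed ellipticity constants. By (a) and (e), the homogenisation limit and the limit $\varepsilon\to0$ may be taken jointly, in any manner.
3. Compact Riemannian manifolds of dimension at most three.
4. Fractals satisfying (U), such as all generalised Sierpiński carpets in $\mathbb R^3$ and $\mathbb R^4$ [3], or the product of two Sierpiński gaskets and a circle ($d\approx3.73$).
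5. Jump forms on $\mathbb T^n$ with measurable symmetric kernels comparable to $|x-y|^{-n-\alpha}$, where $n/2<\alpha<2$.

The counterterms come from a deterministic fixed-point equation. They inherit the common symmetries of $L$ and $r_\varepsilon$, so they are constants in homogeneous situations. We do not compute their asymptotics, and we do not treat the endpoint $d=4$.

### Method

Our gluing step resembles an idea of Dahlqvist, Diehl and Driver [8]. On a curved space, expansions at different base points cannot be re-expanded into each other exactly. They require agreement only to a finite order, the *transport precision*, and show that reconstruction survives if this order is high enough.

We work with base points $-\lambda$ on the spectral axis. Re-expansion is the resolvent identity, and it costs a factor $\lambda^2$. At $-\lambda$, a finite expansion describes the resolvent to precision $\lambda^{-4}$, provided $\varepsilon$ is a fixed large power of $1/\lambda$. These descriptions can therefore be glued. No Schauder estimate is needed.

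To control the expansion, we absorb the divergent diagrams into the generator. They form a positive jump kernel, so they increase the Dirichlet form and preserve (U). Each remaining diagram is bounded by splitting it into two spanning trees.

Resolvent expansions with a self-consistent self-energy are familiar from localisation theory [10]. Renormalisation by removing fully paired intervals is used by Deng and Shen [9] for the weakly coupled model on $\mathbb T^4$. Decomposition into two spanning trees is a familiar property of $\phi^4$ graphs.

## 2. Reconstruction from finite precision

For self-adjoint $H,H'$, whenever the inverses exist,

$$(H+z)^{-1}-(H'+z)^{-1}=\frac{H+\lambda}{H+z}\big[(H+\lambda)^{-1}-(H'+\lambda)^{-1}\big]\frac{H'+\lambda}{H'+z}.\tag{1}$$

Put $e(H)=\min(0,\inf\operatorname{spec}H)$. If $e(H)>-\lambda$, then $(\lambda+e(H))^{-1}=\max(\lambda^{-1},\|(H+\lambda)^{-1}\|)$. If also $e(H')>-\lambda$, it follows that

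$$|e(H)-e(H')|\le\lambda^2\|(H+\lambda)^{-1}-(H'+\lambda)^{-1}\|.\tag{2}$$

**Lemma 3.** Let $\lambda_j=2^j$. Suppose that self-adjoint operators $H_j$ satisfy, for all $j\ge J$, the bounds $H_j,H_{j+1}\ge-\lambda_j/2$ and
$$\|(H_j+\lambda_j)^{-1}-(L+\lambda_j)^{-1}\|\le C\lambda_j^{-1-\kappa/2},$$
$$\|(H_j+\lambda_j)^{-1}-(H_{j+1}+\lambda_j)^{-1}\|\le C\lambda_j^{-4}.$$
If $J$ is large in terms of $C$, then $H_j$ converges in norm resolvent sense to a self-adjoint $H\ge-3\lambda_J/4$, and
$$\|(H+\lambda_j)^{-1}-(H_j+\lambda_j)^{-1}\|\le 50C\lambda_j^{-4}\qquad(j\ge J).$$

*Proof.* By (2), $|e(H_i)-e(H_{i+1})|\le C\lambda_i^{-2}$. Hence $H_i\ge-3\lambda_J/4$ for all $i\ge J$. For $i\ge j\ge J$, (1) gives
$$\|(H_i+\lambda_j)^{-1}-(H_{i+1}+\lambda_j)^{-1}\|\le(5\lambda_i/\lambda_j)^2C\lambda_i^{-4}.$$
So $(H_i+\lambda_j)^{-1}$ converges to a self-adjoint $R_j$, with the stated error. The $R_j$ satisfy the resolvent identity and therefore have a common kernel. This kernel is trivial, because $\lambda_jR_j\to1$ strongly. Set $H=R_j^{-1}-\lambda_j$, which does not depend on $j$. ∎

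## 3. Kernels and diagrams

Fix
$$\beta=2000\kappa^{-2},\qquad N=\lceil(\beta+3)/\kappa\rceil,\qquad g=\lambda^{-\kappa}.$$
The parameter $\lambda\ge2$ is always sufficiently large. Thresholds and implicit constants depend only on the data listed in Theorem 1, never on $\varepsilon$ or $\lambda$. We abbreviate $r=r_\varepsilon$.

### Propagators

For a kernel $K$, let $|K|_p$ be the larger of $\sup_x\|K(x,\cdot)\|_p$ and $\sup_y\|K(\cdot,y)\|_p$. Then $\|K\|\le|K|_1$. For $p=1,2$, the composition $KK'$ satisfies $|KK'|_p\le\min(|K|_1|K'|_p,|K|_p|K'|_1)$. For a bounded operator $B$ we have $|KBK'|_\infty\le|K|_2\|B\||K'|_2$. By (R1), $|r|_2\lesssim\varepsilon^{\kappa-1}$.

Write
$$\nabla f(x,y)=f(x)-f(y),\qquad \mathcal D_K(f)=\tfrac12\iint K\,(\nabla f)^2,\qquad [f]=\mathcal E_1(f)^{1-\kappa}\|f\|_2^{2\kappa}.$$

We use Varopoulos's theorem [21, Ch. II]. For a symmetric Dirichlet form $\mathcal A$ with generator $A$, and $d>2$, the bound $\|e^{-tA}\|_{1\to\infty}\le C_1t^{-d/2}$ for all $t>0$ is equivalent to $\|f\|_{2d/(d-2)}^2\le C_2\mathcal A(f)$. Each constant is controlled by the other and $d$. Applying this to $\mathcal E_1$ and interpolating gives

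$$\|f\|_4^2\lesssim[f]\le\mathcal E_1(f).\tag{3}$$

Let $\mathcal S$ be the set of symmetric kernels $S\ge0$ with $|S|_1<\infty$. For $S\in\mathcal S$, the Dirichlet form $\mathcal A=\mathcal E+\mathcal D_S$ has generator $A_S=L+S1-S$, where the function $S1$ acts by multiplication. Put $\mathcal A_\lambda=\mathcal A+\lambda\|\cdot\|_2^2$, and let $p_t$ be the kernel of $e^{-t(A_S+\lambda)}$. Since $\mathcal A\ge\mathcal E$, Varopoulos's theorem and the Markov property give, uniformly in $S$,

$$0\le p_t\lesssim e^{-\lambda t/2}t^{2\kappa-2},\qquad|p_t|_1\le e^{-\lambda t},\qquad\mathcal D_{p_t}(f)\le\min\big(t\mathcal A(f),2\|f\|_2^2\big).\tag{4}$$

Hence $G=G_S=(A_S+\lambda)^{-1}$ and $G^\tau=\int_\tau^\infty p_t\,dt$, for $0<\tau\le1$, satisfy

$$|G|_1\le\lambda^{-1},\qquad|G|_2\lesssim g,\qquad|G-G^\tau|_2\lesssim\tau^\kappa,\qquad|G^\tau|_\infty\lesssim\tau^{2\kappa-1}.\tag{5}$$

In particular $\|W(L+\lambda)^{-1}\|\lesssim g\|W\|_2$ for a real potential $W\in L^2$. So $L+W$ is self-adjoint on $D(L)$ and has compact resolvent.

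### Two spanning trees

A *chain* is a nonempty finite ordered set. Its *links* join consecutive points. Given a matching on a union of chains, a nonempty interval in one chain is *closed* if it is a union of matched pairs. Each point $v$ carries a variable $x_v\in X$. A kernel placed on a link or pair is evaluated at the variables of its endpoints.

**Lemma 4.** Consider a perfect matching on two chains with no closed interval. Put kernels $K_e\ge0$ on the links, and kernels $r_P\ge0$ with $|r_P|_1\le1$ on the pairs. Fix a root pair $\{v,v'\}$. Then
$$\int\prod_eK_e\prod_{P\ne\{v,v'\}}r_P\prod_{w\ne v,v'}dx_w\le\prod_e|K_e|_2 .$$
For a link $e$ with endpoint $v$, one may replace $|K_e|_2$ by the $L^2$ norm of $K_e$ in its other variable, with $x_v$ fixed.

*Proof.* Contract each of the $n$ pairs to a vertex. The links form a multigraph with $2n-2$ edges. A union of $m\ge1$ pairs consists of at least two maximal intervals, so it spans at most $2m-2$ links. By Nash-Williams's theorem [20], this is exactly the condition for the edges to split into two forests. By counting, both forests are spanning trees.

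Apply Cauchy–Schwarz with respect to the measure $\prod r_P\prod dx_w$, with one tree in each factor. In each factor, integrate the pairs from the leaves towards the root. Each step uses
$$\iint K_e(x_u,x_w)^2\,r_P(x_w,x_{w'})\,dx_w\,dx_{w'}\le\|K_e(x_u,\cdot)\|_2^2$$
or its transpose. ∎

A perfect matching $\pi$ of $\{1,\dots,2n\}$ is *irreducible* if it has no proper closed interval. For $n\ge2$, this implies that $1$ and $2n$ are not paired. Define
$$\Sigma_\pi(x_1,x_{2n})=\int\prod_{i=1}^{2n-1}K_i(x_i,x_{i+1})\prod_{\{i,j\}\in\pi}r(x_i,x_j)\,dx_2\cdots dx_{2n-1}.$$
Let $\Sigma_n[K]=\Sigma_n[K;r]$ be the sum over irreducible $\pi$, with every $K_i=K$. By reflection, it is symmetric when $K$ is.

**Lemma 5.** For irreducible $\pi$ and any $j$,

$$|\Sigma_\pi|_1\le|K_j|_\infty\prod_{i\ne j}|K_i|_2,\tag{6}$$
$$|\Sigma_\pi|_1\lesssim\varepsilon^{\kappa-1}\prod_i|K_i|_2.\tag{7}$$

If $n\ge2$, the bound (7) also holds for the integral obtained by fixing the variables of any one pair, omitting its factor $r$, and integrating all other variables.

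*Proof.* Deleting a link leaves two chains with no closed interval. So Lemma 4, rooted at $1$ or at $2n$, gives (6).

For the last assertion, one endpoint lies outside the fixed pair, say $2n$. Integrating $x_{2n}$ first costs $|K_{2n-1}|_2|r|_2$. Apply Lemma 4 to what remains, regarding $\{2n\}$ as a second chain whose pair carries the constant kernel $1/\mu(X)$. This also proves (7) for $n\ge2$. For $n=1$, (7) is Cauchy–Schwarz. ∎

The next estimate replaces Taylor expansion. For a symmetric kernel $K\ge0$, set
$$\mathcal N_K(f)=\int\|K(x,\cdot)(f-f(x))\|_4^2\,dx.$$

**Lemma 6.** Let $n\ge2$ and let $\pi$ be irreducible. Suppose that one link $e_0$ carries $\Delta\ge0$ and all others carry $K$. Then
$$\mathcal D_{\Sigma_\pi}(f)\lesssim|\Delta|_2\Big(|K|_2^{2n-4}\mathcal N_K(f)+|K|_2^{2n-2}[f]\Big).$$

*Proof.* Fix $x_1,\dots,x_{2n}$ with $D=|f(x_1)-f(x_{2n})|>0$. Call a link or pair *steep* if $|\nabla f|\ge D/(2n)$ on it.

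First consider the region where a given pair is steep. Bound $D^2$ by $4n^2(\nabla f)^2$ on that pair and use the last assertion of Lemma 5. By (R1) and (R2),

$$\mathcal D_r(f)\lesssim\min(\varepsilon\mathcal E_1(f),\|f\|_2^2)\le\varepsilon^{1-\kappa}[f].\tag{8}$$

This gives the second term.

Now suppose that no pair is steep. Let $W$ be the set of points reachable from $1$ through pairs and non-steep links. It is a union of pairs and does not contain $2n$. The number of links leaving $W$ is therefore odd. It is not one, since $W$ would then be a proper closed interval. So at least three links are steep.

Choose steep links $e,e'\ne e_0$, labelled so that the value of $K$ on $e'$ is at most its value on $e$. The product of $D^2$ and these two values is at most $4n^2Q$ evaluated on $e$, where $Q(x,y)=K(x,y)^2\nabla f(x,y)^2$. Delete $e'$, put $Q$ on $e$, and apply Lemma 4 rooted at an endpoint of $e$. Since $\int\|Q(x,\cdot)\|_2\,dx=\mathcal N_K(f)$, summing over $e,e'$ gives the first term. ∎

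### Changing the noise

For a partial matching $\pi$ of $\{1,\dots,k\}$, define a random kernel with $k+1$ links by
$$T_\pi(x_0,x_{k+1})=\int\prod_{i=0}^kK_i(x_i,x_{i+1})\prod_{\{i,j\}\in\pi}r(x_i,x_j)\ {:}\!\prod_{i\text{ unmatched}}\!\xi_\varepsilon(x_i){:}\ dx_1\cdots dx_k .$$
Colons denote Wick products. We write $\|T\|_*=(\mathbb E\|T\|_{\rm HS}^2)^{1/2}$.

**Lemma 7.** Consider $T_\pi$, or $\Sigma_\pi$ with $n\ge2$, and suppose that all its $m$ links carry $G^\tau$. Replace $\xi_\varepsilon$ by a member $\xi'_{\varepsilon'}$ of any regularisation, where $\varepsilon,\varepsilon'\le\eta$, and keep $G$ fixed. Then the diagram changes by $O(\eta^{1/16}\tau^{-4m})$ in $\|\cdot\|_*$.

*Proof.* The norm $\|f\|_\circ=\|f\|_\infty+\mathcal E_1(f)^{1/2}$ is submultiplicative. We have $G^\tau(x,y)=\int G^{\tau/2}(x,z)p_{\tau/2}(z,y)\,dz$. For fixed $z$, both factors have $\|\cdot\|_\circ\lesssim\tau^{-2}$, by (4), (5) and the spectral theorem. So the product of the links is an integral, over a finite measure, of products $\prod_if_i(x_i)$ with $\prod_i\|f_i\|_\circ\lesssim\tau^{-4m}$.

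Let $R$ be the operator with kernel $r$. For one such product, $\Sigma_\pi$ becomes
$$(f_1Rf_a)\otimes(f_{2n}Rf_b)\prod\langle f_i,Rf_j\rangle,$$
where $a,b$ are the partners of $1,2n$ and the product runs over the other pairs. Similarly, $T_\pi$ becomes $f_0\otimes f_{k+1}$ times a fixed polynomial in the $\xi_\varepsilon(f_i)$ and $\langle f_i,Rf_j\rangle$, linear in each $f_i$.

Since $0\le R\le1$, (R3) gives
$$\|(1-R)f\|_2^2\le\langle f,(1-R)f\rangle=\mathbb E\xi(f)^2-\mathbb E\xi_\varepsilon(f)^2\lesssim\varepsilon^{1/8}\mathcal E_1(f).$$
Thus replacing $(R,\xi_\varepsilon)$ by $(1,\xi)$ changes each expression by $O(\varepsilon^{1/16}\prod\|f_i\|_\circ)$. The same holds for $\xi'_{\varepsilon'}$. ∎

## 4. The dressed propagator

**Lemma 8.** The equation

$$S=\sum_{n=1}^N\Sigma_n[G_S]\tag{9}$$

has a unique solution $S=S_{\varepsilon,\lambda}\in\mathcal S$. The bounded functions $\hat c_{\varepsilon,\lambda}=S_{\varepsilon,\lambda}1$ satisfy

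$$\|\hat c_{\varepsilon,\lambda}-\hat c_{\varepsilon,2\lambda}\|_\infty\lesssim\lambda^{1-2\kappa}.\tag{10}$$

*Proof.* By (7), the right side of (9) lies in $\mathcal S$. The resolvent identity and (5) give $|G_S-G_{S'}|_\infty\lesssim g^2|S-S'|_1$. By (6), the right side is therefore a contraction for $|\cdot|_1$.

For the solutions $S,S'$ at $\lambda$ and $2\lambda$, the same argument gives $|S-S'|_1\lesssim g^2(\lambda+|S-S'|_1)$. This proves (10). ∎

The norm $|S|_1$ may diverge as $\varepsilon\to0$, but the form $\mathcal D_S$ does not.

**Lemma 9.** The solution of (9) and its propagator $G=G_S$ satisfy
$$\mathcal D_S(f)\lesssim[f],\qquad\mathcal N_G(f)\lesssim g^2[f],\qquad\mathcal D_{\Sigma_1[G]}(f)\lesssim\varepsilon^\kappa[f].$$

*Proof.* We first prove these bounds with $[f]_{\mathcal A}=\mathcal A_1(f)^{1-\kappa}\|f\|_2^{2\kappa}$ in place of $[f]$.

Since $\Sigma_1[G](x,y)=r(x,y)\int_0^\infty p_t(x,y)\,dt$, (R1), (4) and (8) give
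$$\mathcal D_{\Sigma_1[G]}(f)\lesssim[f]_{\mathcal A}\Big(\int_0^\varepsilon\varepsilon^{2\kappa-2}t^{1-\kappa}dt+\int_\varepsilon^\infty t^{2\kappa-2}\varepsilon^{1-\kappa}dt\Big)\lesssim\varepsilon^\kappa[f]_{\mathcal A}.$$

For bounded $\varphi$ and $u\in D(L)$, symmetry of $p_t$ gives

$$\tfrac1t\langle\varphi u,(1-p_t)(\varphi u)\rangle=\big\langle\varphi^2u,\tfrac{1-p_t}{t}u\big\rangle+\tfrac1{2t}\iint p_t(y,z)u(y)u(z)\nabla\varphi(y,z)^2\,dy\,dz.\tag{11}$$

As $t\downarrow0$, the left side increases to $\mathcal A_\lambda(\varphi u)$, which is finite exactly when $\varphi u\in\mathcal F$.

Let $f\in\mathcal F$ be bounded. Take $\varphi_x=f-f(x)$ and $u_x=G^\tau(x,\cdot)\ge0$, so that $(A_S+\lambda)u_x=p_\tau(x,\cdot)$. Note that $\int u_x(y)u_x(z)\,dx\lesssim g^2$. Let $t\downarrow0$ in (11) and integrate in $x$. Fatou's lemma, (4) and (5) yield
$$\int\mathcal A_\lambda(\varphi_xu_x)\,dx\lesssim|G^\tau|_\infty\mathcal D_{p_\tau}(f)+g^2\mathcal A(f)\lesssim(\tau^{2\kappa}+g^2)\mathcal A(f).$$
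Also $\int\|\varphi_xu_x\|_2^2\,dx\lesssim g^2\|f\|_2^2$. Apply (3) and Hölder's inequality, and let $\tau\downarrow0$. This gives $\mathcal N_G(f)\lesssim g^2[f]_{\mathcal A}$. Truncation extends the bound to all $f\in\mathcal F$.

Lemma 6 and (9) now give $\mathcal D_S(f)\lesssim[f]_{\mathcal A}$. By Young's inequality, $\mathcal D_S(f)\le\frac12\mathcal A_1(f)+C\|f\|_2^2$. Hence $\mathcal A_1\lesssim\mathcal E_1$, and so $[f]_{\mathcal A}\lesssim[f]$. ∎

To compare two propagators we use De Giorgi–Stampacchia truncation.

**Lemma 10.** Let $S,S'\in\mathcal S$ satisfy $\mathcal D_S(f)+\mathcal D_{S'}(f)\lesssim[f]$ and $\mathcal D_{|S-S'|}(f)\le\theta[f]$ for all $f\in\mathcal F$. Then $|G_S-G_{S'}|_2\lesssim\theta$.

*Proof.* We may assume $\theta>0$. For $\|h\|_2\le1$, put
$$u=G_{S'}h,\qquad w=\theta^{-1}(G_S-G_{S'})h,\qquad b=\theta^{-1}|S-S'|.$$
We must show that $\|w\|_\infty\lesssim1$. By (5), $\|u\|_\infty+\mathcal E_1(u)\lesssim1$. Since $(A_S+\lambda)w=\theta^{-1}(A_{S'}-A_S)u$,

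$$|\mathcal A_\lambda(w,\psi)|\le\iint b\,|\nabla u||\nabla\psi|\qquad(\psi\in\mathcal F).\tag{12}$$

Taking $\psi=w$ gives $\mathcal E_1(w)\lesssim1$.

For bounded $\varphi\in\mathcal F$, (11) for $S'$ gives
$$\mathcal E_1(\varphi u)\lesssim|\langle\varphi^2u,h\rangle|+\mathcal E_1(\varphi)\lesssim\mathcal E_1(\varphi),$$
where the last step uses (3). Thus $[\varphi u]\lesssim[\varphi]$. From $\varphi(x)\nabla u=\nabla(\varphi u)-u(y)\nabla\varphi$ we obtain

$$\iint b(x,y)\,\varphi(x)^2\,\nabla u(x,y)^2\,dx\,dy\lesssim[\varphi].\tag{13}$$

Let $w_k=(w-k)_+$. For $k>l\ge0$, take $\varphi=\min(1,w_l/(k-l))$. If $\nabla w_k(x,y)\ne0$, then $\varphi(x)=1$ or $\varphi(y)=1$. The Markov property gives $\mathcal A_\lambda(w,w_k)\ge\mathcal E_1(w_k)$. So (12), (13) and Cauchy–Schwarz imply
$$\mathcal E_1(w_k)\lesssim[\varphi]\le(k-l)^{-2}[w_l].$$
Also $\|w_k\|_2^2\le(k-l)^{-2}\|w_l\|_4^4\lesssim(k-l)^{-2}[w_l]^2$. Together these give
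$$[w_k]\lesssim(k-l)^{-2}[w_l]^{1+\kappa}.$$
Put $k_j=M(1-2^{-j})$. For a sufficiently large constant $M$, induction gives $[w_{k_j}]\le4^{-j/\kappa}[w_0]$. Hence $w\le M$. The same argument applies to $-w$. ∎

**Lemma 11.** Let $G,G'$ be the propagators given by (9) for $\xi_\varepsilon,\xi'_{\varepsilon'}$ at the same $\lambda$. If $\varepsilon,\varepsilon'\le\lambda^{-\beta}$, then $|G-G'|_2\lesssim\lambda^{-5}$.

*Proof.* Let $\theta$ be the best constant in $\mathcal D_{|S-S'|}(f)\le\theta[f]$. It is finite by Lemma 9. By the same lemma, the terms $n=1$ in (9) contribute $O(\lambda^{-\beta\kappa})=O(\lambda^{-5})$ to $\theta$.

Let $n\ge2$. Telescope $\Sigma_n[G;r]-\Sigma_n[G';r]$ over the links, and apply Lemmas 6 and 9 with $K=G+G'$ and $\Delta=|G-G'|$. The contribution is $O(g^2|G-G'|_2)$.

It remains to treat $\Sigma_n[G';r]-\Sigma_n[G';r']$, which has $m=2n-1$ links. If $m\ge5/\kappa$, each term separately contributes $O(g^m)=O(\lambda^{-5})$.

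If $m<5/\kappa$, replace $G'$ by $(G')^\tau$ with $\tau=\lambda^{-5/\kappa}$. By Lemma 6 and (5), this costs $O(\tau^\kappa)=O(\lambda^{-5})$. By Lemma 7, the remaining difference $W$ satisfies

$$\|W\|_{\rm HS}\lesssim\lambda^{-\beta/16+100/\kappa^2}\le\lambda^{-5}.\tag{14}$$

Moreover $\mathcal D_{|W|}(f)\lesssim\|W\|_{\rm HS}\|f\|_4^2\lesssim\|W\|_{\rm HS}[f]$.

We have shown that $\theta\lesssim g^2|G-G'|_2+\lambda^{-5}$. Apply Lemma 10 and absorb the first term. ∎

## 5. The resolvent at one base point

Let $S$ solve (9), and write $G=G_S$ and $\Sigma_n=\Sigma_n[G]$. Put
$$\hat H=\hat H_{\varepsilon,\lambda}=L-\xi_\varepsilon+\hat c_{\varepsilon,\lambda},\qquad\text{so that}\qquad\hat H+\lambda=G^{-1}-\xi_\varepsilon+S.$$
Define $T_0=G$ and
$$T_k=G\Big(\xi_\varepsilon T_{k-1}-\sum_{1\le n\le k/2}\Sigma_nT_{k-2n}\Big),\qquad1\le k\le2N.$$
With $\mathcal P=\sum_{k=0}^{2N}T_k$, telescoping gives

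$$(\hat H+\lambda)\mathcal P=1+\mathcal R,\qquad\mathcal R=-\xi_\varepsilon T_{2N}+\sum_{\substack{n\le N,\ k\le2N\\k+2n>2N}}\Sigma_nT_k.\tag{15}$$

For fixed $\varepsilon$, all integrals below converge absolutely, since $\xi_\varepsilon$ has bounded variance and $|G|_1<\infty$. Call a partial matching *admissible* if it has no closed interval.

**Lemma 12.** For $1\le k\le2N$, $T_k$ is the sum of $T_\pi$ over admissible $\pi$, with all links equal to $G$. In particular $T_k$ is symmetric. For admissible $\pi$ and arbitrary links,

$$\|T_\pi\|_*\lesssim\prod_{i=0}^k|K_i|_2.\tag{16}$$

*Proof.* Unroll the recursion. This gives a sum over families of disjoint intervals, each carrying an irreducible matching and a sign $-1$, with a noise at every other point. Expand these noises by Wick's formula.

The intervals on which a given $\pi$ is irreducible are its minimal closed intervals. They are disjoint, because a nonempty intersection of closed intervals is closed. So $T_\pi$ occurs once for each subfamily of them, with alternating signs. The total coefficient is $1$ if $\pi$ is admissible and $0$ otherwise.

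To compute $\|T_\pi\|_*^2$, take two copies of $\{1,\dots,k\}$ and sum over pairings of the unmatched points of one copy with those of the other. No closed interval results. The integrals over $x_0$ and $x_{k+1}$ cost $|K_0|_2^2|K_k|_2^2$, and Lemma 4 bounds the rest. ∎

**Lemma 13.** For $1\le k\le2N$ and every integer $s\ge1$,
$$\mathbb E\operatorname{Tr}T_k^{2s}\lesssim_s\lambda^2(\lambda^{-1}g^k)^{2s}.$$

*Proof.* For an integer $j\ge0$, say that $K$ has *order* $j$ if
$$|K|_1\lesssim\lambda^{-1-j},\qquad|K|_2\lesssim g\lambda^{-j},\qquad\text{and, when }j\ge1,\quad|K|_\infty\lesssim g^2\lambda^{1-j}.$$
Then $G$ has order $0$ and the composition $G^2$ has order $1$.

Consider a cycle of $2n$ points with a perfect matching. Put $r$ on the pairs, and kernels with orders summing to $J$ on the links. An *arc* is an interval of a chain obtained by deleting one link of the cycle. We claim that if every closed arc contains a link of positive order, then the integral is $O(\lambda^{2-J}g^{2n})$. We use induction on $n$.

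Suppose first that every closed arc contains all the points. The hypothesis forces at least two links of positive order. Bound these two in $|\cdot|_\infty$ and apply Lemma 4 to the remaining two chains. This gives the claim.

Otherwise take a minimal closed arc, with $n'<n$ pairs and total order $j\ge1$. It is irreducible, so by (6) its kernel $B$ satisfies $|B|_1\lesssim g^{2n'}\lambda^{1-j}$. Let $K_1,K_2$ be the adjacent links, of orders $j_1,j_2$. By the composition inequalities, $K_1BK_2$ is $g^{2n'}$ times a kernel of order $j+j_1+j_2\ge1$. Replace the arc and its adjacent links by this single link. The hypothesis persists, because an arc avoiding the new link is an arc of the old cycle. The claim follows by induction.

By Wick's formula, $\mathbb E\operatorname{Tr}T_k^{2s}$ is a sum of such cycles with $n=sk$. The $2s$ links between consecutive factors carry $G^2$, and the others carry $G$. A closed arc without a $G^2$ link would lie inside one factor $T_\pi$. This is impossible, since $\pi$ is admissible and Wick products have no self-contractions. Apply the claim with $J=2s$. ∎

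An event holds *with overwhelming probability* if its complement has probability $O_p(\lambda^{-p})$ for every $p$.

**Proposition 14.** Let $\varepsilon\ge\lambda^{-2\beta}$, and let $V$ be a deterministic real function with $\|V\|_\infty\lesssim\lambda^{1-2\kappa}$. The following hold with overwhelming probability.

1. $\|(\hat H+V+\lambda)^{-1}-(L+\lambda)^{-1}\|\lesssim\lambda^{-1-\kappa/2}$.
2. $\hat H+V\ge-\lambda/2$.
3. Let $\hat H'$ be built from a regularisation $\xi'_{\varepsilon'}$ jointly Gaussian with $\xi_\varepsilon$. If $\varepsilon,\varepsilon'\in[\lambda^{-2\beta},\lambda^{-\beta}]$, then
$$\|(\hat H+V+\lambda)^{-1}-(\hat H'+V+\lambda)^{-1}\|\lesssim\lambda^{-4}.$$

*Proof.* We use Gaussian hypercontractivity: all moments of a Hilbert-space-valued Gaussian polynomial of bounded degree are comparable.

*Part 1.* Cauchy–Schwarz and hypercontractivity give
$$\|\xi_\varepsilon T_{2N}\|_*^2=\int\mathbb E\big[\xi_\varepsilon(x)^2\|T_{2N}(x,\cdot)\|_2^2\big]dx\lesssim\varepsilon^{-d/2}\|T_{2N}\|_*^2.$$
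With (7), (16) and the choice of $N$, this yields $\|\mathcal R\|_*\lesssim\varepsilon^{-1}g^{2N}\le\lambda^{-6}$. By Lemma 13 and Markov's inequality, with overwhelming probability
$$\|\mathcal R\|\le\lambda^{-5},\qquad\|T_k\|\le\lambda^{-1-\kappa/2}\quad(1\le k\le2N).$$
By (15), the self-adjoint operator $\hat H+\lambda$ is then surjective, hence invertible. Its inverse $Y=\mathcal P(1+\mathcal R)^{-1}$ satisfies

$$\|Y-\mathcal P\|\lesssim\lambda^{-6}.\tag{17}$$

Lemma 9 gives $0\le\mathcal D_S(f)\lesssim[f]\le g(\mathcal E(f)+\lambda\|f\|_2^2)$. Hence $\|G-(L+\lambda)^{-1}\|\lesssim g/\lambda$. This proves part 1 for $V=0$. Since $\|YV\|\lesssim g^2$, a Neumann series proves it in general.

*Part 2.* By (10), for each $i\ge0$,
$$\hat H_{\varepsilon,\lambda}+V=\hat H_{\varepsilon,2^i\lambda}+V^{(i)},\qquad\|V^{(i)}\|_\infty\lesssim(2^i\lambda)^{1-2\kappa}.$$
Apply part 1 at every $2^i\lambda$ and take a union bound. The resolvent at $-2^i\lambda$ has norm at most $2/(2^i\lambda)$, so there is no spectrum in $(-\frac32 2^i\lambda,-\frac12 2^i\lambda)$. These intervals cover $(-\infty,-\lambda/2)$.

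*Part 3.* We claim that $\|\mathcal P-\mathcal P'\|_*\lesssim\lambda^{-5}$. The term $k=0$ is covered by Lemma 11. By (16), every $T_\pi$ with at least $5/\kappa$ links is itself $O(\lambda^{-5})$. In the other diagrams, replace both $G$ and $G'$ by $(G')^\tau$ with $\tau=\lambda^{-5/\kappa}$. This costs $O(\lambda^{-5})$, by (16), (5) and Lemma 11. Lemma 7 bounds the remaining difference as in (14), which proves the claim.

By hypercontractivity and (17), $\|Y-Y'\|\lesssim\lambda^{-4}$ with overwhelming probability. The difference in part 3 equals $(1+YV)^{-1}(Y-Y')(1+VY')^{-1}$. ∎

## 6. Proof of Theorem 1

**Construction.** Use the heat regularisation. Let $\lambda_j=2^j$ and $\varepsilon_j=\lambda_j^{-\beta}$. Fix a large $j_0$, depending only on $d$, $C_*$ and $\mu(X)$. Define
$$V_{j_0}=0,\qquad V_{j+1}=V_j+\hat c_{\varepsilon_{j+1},\lambda_j}-\hat c_{\varepsilon_{j+1},\lambda_{j+1}}.$$
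By (10), $\|V_j\|_\infty\lesssim\lambda_j^{1-2\kappa}$. Put $H_j=\hat H_{\varepsilon_j,\lambda_j}+V_j$. The recursion is chosen so that also
$$H_{j+1}=\hat H_{\varepsilon_{j+1},\lambda_j}+V_j .$$

Both $\varepsilon_j$ and $\varepsilon_{j+1}$ lie in $[\lambda_j^{-2\beta},\lambda_j^{-\beta}]$. By Proposition 14, the hypotheses of Lemma 3 hold for all $j\ge J$ with probability $1-O_p(\lambda_J^{-p})$. Almost surely they hold for some $J$, and Lemma 3 defines $H=\lim H_j$.

**(b)** The tail bound follows from $H\ge-3\lambda_J/4$ on the event just described. Norm limits of compact resolvents are compact.

**(c)** Lemma 3 gives the resolvent bound at each $\lambda_j$ with $j\ge J$. Identity (1) extends it to $[\lambda_j,\lambda_{j+1}]$. By the min–max principle,
$$|(E_k(H)+\lambda)^{-1}-(E_k(L)+\lambda)^{-1}|\lesssim\lambda^{-1-\kappa/2}.$$
Take $\lambda=E_k(L)$.

**(a)** Given any regularisation and $\varepsilon\in(\varepsilon_{j+1},\varepsilon_j]$ with $j$ large, set
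$$c_\varepsilon=\hat c_{\varepsilon,\lambda_j}+V_j .$$
Here $\hat c$ is computed from the given regularisation, while $V_j$ is as above. For the remaining $\varepsilon$, set $c_\varepsilon=0$.

Compare $H_\varepsilon$ with $H_j$ by Proposition 14, and $H_j$ with $H$ by Lemma 3. With probability $1-O_p(\lambda_j^{-p})$, both $H_\varepsilon$ and $H$ are at least $-3\lambda_j/4$, and their resolvents at $-\lambda_j$ differ by $O(\lambda_j^{-4})$. By (1) and (2),
$$\|(H_\varepsilon+\mathrm i)^{-1}-(H+\mathrm i)^{-1}\|+|e(H_\varepsilon)-e(H)|\lesssim\lambda_j^{-2}\lesssim\varepsilon^{2/\beta}.$$
Off this event the resolvent difference is at most $2$. This proves the moment bound with $\delta=2/\beta$. Norm resolvent convergence, together with the convergence of $e(H_\varepsilon)$, gives convergence of the semigroups.

**(d)** By the Cameron–Martin theorem, $H_j(\xi+h)\to H(\xi+h)$ almost surely. On the other hand, $H_j(\xi+h)=H_j(\xi)-e^{-\varepsilon_jL}h$. The functions $e^{-\varepsilon_jL}h$ are uniformly bounded and converge to $h$ in $L^2$, so they converge strongly as multiplication operators. The strong resolvent limit is therefore $H(\xi)-h$.

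**(e)** The convergence $H_j\to H$ in probability is uniform in $n$. So it suffices to prove continuity of each $H_j$ in $L$.

Fix $\varepsilon$ and $\lambda$. The operators $e^{-tL_n}$ converge in norm and have bounded traces, so they converge in Hilbert–Schmidt norm. Thus the heat-regularised noises converge in $L^2(\Omega\times X)$. Their covariances are uniformly bounded and converge in measure.

Suppose that $S_n\to S$ in $L^1(X^2)$, with $S_n\in\mathcal S$ and $\sup_n|S_n|_1<\infty$. Then $S_n1-S_n\to S1-S$ strongly. Since $L$ has compact resolvent, $L_n+S_n1-S_n\to A_S$ in norm resolvent sense. The heat kernels converge as before, and by (4) the propagators converge in $L^1(X^2)$. Hence the right side of (9) converges in $L^1(X^2)$. By (7), it stays bounded in $|\cdot|_1$.

It follows that every Picard iterate of (9), started at $0$, converges as $n\to\infty$. The contraction is uniform in $n$, so the fixed points converge in $L^1(X^2)$. The functions $\hat c_{\varepsilon,\lambda}$ therefore converge in $L^1$. Being uniformly bounded, they converge in $L^2$.

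Thus the operator $H_j$ built from $L_n$ is $L_n+W_n$, where $W_n\to W$ in $L^2$ in probability. The bound $\|W(L_n+\lambda)^{-1}\|\lesssim g\|W\|_2$ is uniform in $n$. Approximating $W$ by bounded functions shows that $W_n(L_n+\lambda)^{-1}\to W(L+\lambda)^{-1}$ in norm, in probability. A Neumann series at large $\lambda$ completes the proof. ∎

## 7. Proof of Theorem 2

Choose $M\ge1$ such that, with probability at least $0.99$, we have $H\ge-M$ and
$$\|\lambda(H+\lambda)^{-1}-\lambda(L+\lambda)^{-1}\|\le\tfrac14\qquad\text{for all }\lambda\ge2M.$$
Let $u\in\mathcal F$ with $\|u\|_2=1$. Put $U=\{u\ne0\}$ and $h=\mu(U)^{-1/2}1_U$, so that $\|h\|_2=1$. By (d), the Cameron–Martin formula and Cauchy–Schwarz, the inequality $H-h\ge-M$ fails with probability at most $(0.01\,e)^{1/2}<\frac12$. Fix a realisation for which all these inequalities hold.

Take $\lambda=2M+16\mathcal E(u)$ and $v=\lambda(H+\lambda)^{-1}u$. The spectral theorem gives $\|\lambda(L+\lambda)^{-1}u-u\|_2^2\le\mathcal E(u)/\lambda\le\frac1{16}$. Hence $\|v-u\|_2\le\frac12$, and
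$$\tfrac14\mu(U)^{-1/2}\le\langle v,hv\rangle\le\langle v,(H+\lambda)v\rangle=\lambda\langle v,u\rangle\le\tfrac32\lambda.$$
By homogeneity, we have proved the Faber–Krahn inequality
$$\|u\|_2^2\le C\mu(u\ne0)^{1/2}\mathcal E_1(u)\qquad(u\in\mathcal F).$$

We conclude with Grigor'yan's argument [13]. Apply this inequality to $u=(|f|-s)_+$ with $s=\|f\|_2^2/(4\|f\|_1)$. Since $f^2\le u^2+2s|f|$ and $\mu(u\neq0)\le\|f\|_1/s$, we get the Nash inequality
$$\|f\|_2^3\le C\,\mathcal E_1(f)\|f\|_1.$$
For $\|f\|_1=1$, the function $y(t)=\|e^{-t(L+1)}f\|_2^2$ then satisfies $y'\le-cy^{3/2}$, so $y(t)\le Ct^{-2}$. By duality, $\|e^{-t(L+1)}\|_{1\to\infty}\le Ct^{-2}$. ∎
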